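# Localization transition of Bose-Einstein condensates in an eightfold symmetric optical lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of a Bose-Einstein condensate in an eightfold optical lattice show a crossover from ballistic expansion to localization. We prove that it reflects a transition between distinct phases of the two-dimensional continuum model. The single-particle ground state is quasi-periodic in shallow lattices and exponentially localized in deep ones. It narrows monotonically with the lattice intensities, which excludes reentrance. For a square lattice of large depth $sE_R$, the transition occurs when the relative intensity of the second square lattice is $s^{-1/4}e^{-2\sqrt s}$, up to absolute constant factors. We then solve the release from a weak trap of frequency $\omega$, for any fixed repulsive interaction. In the extended phase the radius grows by the factor $\sqrt{1+\sigma\omega^2t^2}$, where $\sigma>0$ is independent of the interaction and non-increasing in the intensities. In the localized phase the ballistic coefficient vanishes.

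## I. Introduction

A quasi-periodic potential is ordered but has no unit cell. It can support extended waves when weak and localized waves when strong, as in the one-dimensional Aubry-André model [1]. Much less is established in higher dimensions, especially in the continuum, where no self-duality is available.

Optical lattices (OLs) make this question accessible with Bose-Einstein condensates (BECs) [2], and an eightfold symmetric OL has been realized [3]. Niu, Tai, Shi and Zhang [4] simulated the release of a BEC into this lattice. They found a broad crossover, with expansion ceasing when the relative intensity $\Gamma$ of the two constituent square lattices exceeds about $0.5$. Szabó and Schneider [5] found a ground-state transition by finite-size scaling, and identified a self-dual point of the tight-binding limit. Experiment and numerics place the transition near $1.8E_R$ for $\Gamma=1$ [6,7], and the interacting Bose glass has since been observed [8].

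Existing theorems do not establish this transition. Kozlov constructed quasi-periodic ground states for weak potentials [9], and ballistic motion is known at high energy [10]. Low-energy localization in the continuum has been proved in one dimension [11]. The higher-dimensional localization theorems concern discrete operators, and either exclude an unspecified set of frequencies [12] or treat potentials with a single phase variable [13]. We know of no earlier proof of a localized ground state in the eightfold OL.

Here we prove that both phases exist, determine the phase boundary of deep lattices up to a constant factor, and derive the transport of an interacting BEC in each phase. No tight-binding approximation is made. Monotonicity follows from Ginibre's duplication method [14], which Miyao has adapted to Schrödinger operators with a bound state [15]. The main new step uses positivity of the ground state in both position and momentum space. It controls resonances at all distances by one weighted estimate, without a multiscale induction.

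Section II defines the model and its phases. Section III locates the transition, and Sec. IV treats the expansion. Section V summarizes the results and states what remains open.

## II. Formalism

The lattice consists of four standing waves $V_0\cos^2(k_Le_j\cdot\mathbf r)$ with $V_0<0$, along
$$e_1=(1,0),\quad e_2=(1,1)/\sqrt2,\quad e_3=(0,1),\quad e_4=(-1,1)/\sqrt2 .$$
Beams 2 and 4 have relative intensity $\Gamma$. We measure length in units of $1/(2k_L)$ and energy in units of $4E_R$, where $E_R=\hbar^2k_L^2/2m$, and set $\hbar=1$. Up to a constant,
$$H=-\nabla^2+vV_A+wV_B,\qquad V_A=\sum_{j=1,3}(1-\cos e_j\cdot x),\quad V_B=\sum_{j=2,4}(1-\cos e_j\cdot x),\tag{1}$$
with $v=|V_0|/8E_R$ and $w=\Gamma v$. We also write $v_1=v_3=v$ and $v_2=v_4=w$. The $e_j$ are rationally independent, and their integer combinations form a dense set $\mathcal M\subset\mathbb R^2$.

In a trap of frequency $\omega$, the BEC obeys the Gross-Pitaevskii (GP) equation
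$$i\partial_t\Psi=(H+\varepsilon|x|^2+g|\Psi|^2)\Psi,\qquad \|\Psi\|_2=1,\quad \varepsilon=\omega^2/4,\quad g\ge0.\tag{2}$$

Let $\psi_\varepsilon>0$ be the ground state of $H+\varepsilon|x|^2$, normalized by $\psi_\varepsilon(0)=1$. Its energy $E_\varepsilon$ tends to $E_0=\inf\operatorname{spec}H$ as $\varepsilon\to0$. In momentum space the trap is $-\varepsilon\nabla_k^2$ and the cosines are shifts with negative coefficients. The Perron-Frobenius theorem therefore gives $\hat\psi_\varepsilon>0$, and hence $\psi_\varepsilon\le1$. Our convention is $\hat f(k)=\int fe^{-ik\cdot x}dx$.

**Lemma 1.** *For every $x$, $\psi_\varepsilon(x)$ is non-increasing in $v$, $w$ and $\varepsilon$. The difference $E_\varepsilon-E_0$ is non-increasing in $v$ and $w$.*

*Proof.* Put $(\beta_1,\beta_2,\beta_3)=(v,w,\varepsilon)$. Let $I_1,I_2,I_3$ be the integrals of $V_A,V_B,|x|^2$ over the time interval $[0,T]$ along a Brownian path with generator $\nabla^2$. Set $Z(x)=\mathbb E_x\exp(-\sum\beta_iI_i)$. By the Feynman-Kac formula, $Z(x)/Z(0)\to\psi_\varepsilon(x)$ and $-T^{-1}\ln Z(0)\to E_\varepsilon$ as $T\to\infty$.

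Take independent paths $X$ from $x$ and $X'$ from $0$. Then $\xi=(X+X')/2$ and $\zeta=(X-X')/2$ are independent and identically distributed. We have
$$\cos e\cdot X'+\cos e\cdot X=2\cos (e\cdot\xi)\cos (e\cdot\zeta),\qquad |X|^2+|X'|^2=2|\xi|^2+2|\zeta|^2,$$
$$\cos e\cdot X'-\cos e\cdot X=2\sin (e\cdot\xi)\sin (e\cdot\zeta),\qquad |X|^2-|X'|^2=4\xi\cdot\zeta .$$
Thus each $I_i-I_i'$ is a positive superposition of products $F(\xi)F(\zeta)$. Expanding the exponential of the cosine terms shows that the joint weight $\exp[-\sum\beta_i(I_i+I_i')]$ is one too. This class is closed under multiplication, and its members have nonnegative expectation. In the weighted two-path measure it follows that
$$\partial_i\ln\frac{Z(0)}{Z(x)}=\langle I_i-I_i'\rangle\ge0,\qquad \partial_i\partial_j\ln Z(0)=\tfrac12\langle(I_i-I_i')(I_j-I_j')\rangle_{x=0}\ge0 .$$
Integrate in the couplings and let $T\to\infty$. ∎

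As $\varepsilon\downarrow0$, $\psi_\varepsilon$ increases to a function $\psi$ with $0<\psi\le1$. By elliptic estimates the convergence is locally uniform and $H\psi=E_0\psi$.

Every bounded solution $f$ of $Hf=E_0f$ is a multiple of $\psi$, by the argument of Ref. [16]. For real $f$, the equation $\nabla\cdot(\psi^2\nabla(f/\psi))=0$ gives
$$\int\chi^2\psi^2|\nabla(f/\psi)|^2\le4\int f^2|\nabla\chi|^2$$
for any cutoff $\chi$. Logarithmic cutoffs send the right side to zero in two dimensions.

We call the lattice **extended** if $\inf\psi>0$, and **localized** if $\psi$ decays exponentially. The two cases have different interference patterns. By Bochner's theorem $\hat\psi$ is a finite positive measure, and it satisfies
$$(k^2+2v+2w-E_0)\hat\psi(k)=\sum_j\frac{v_j}{2}\big[\hat\psi(k+e_j)+\hat\psi(k-e_j)\big].\tag{3}$$

In the extended case $\hat\psi$ has an atom at $0$. Its restriction to $\mathcal M$ also solves Eq. (3), so uniqueness gives a pure Bragg spectrum:
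$$\psi(x)=\sum_{q\in\mathcal M}b_qe^{iq\cdot x},\qquad b_q\ge0,\quad\sum b_q=1.\tag{4}$$

In the localized case $v,w>0$, since otherwise $\psi$ is periodic. Then $\hat\psi$ is continuous and strictly positive, because Eq. (3) would propagate any zero to a dense set.

We will use two ground-state representations. Let $f$ be a positive multiple of $\psi_\varepsilon$, or of a localized $\psi$ when $\varepsilon=0$. Put $p=\hat f$ and $Q(\Phi)=\langle\Phi,(H+\varepsilon|x|^2-E_\varepsilon)\Phi\rangle$. With $\varphi=\hat\Phi/p$,
$$Q(\Phi)=\int f^2|\nabla(\Phi/f)|^2dx\ \ge\ \sum_j\frac{v_j}{8\pi^2}\int p(k)p(k+e_j)\,|\varphi(k+e_j)-\varphi(k)|^2dk.\tag{5}$$
Both relations follow by inserting the eigenvalue equation and completing the square, first for test functions and then by approximation. In the inequality we dropped the trap term, a nonnegative multiple of $\int p^2|\nabla\varphi|^2$.

## III. Localization Transition

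Let $u>0$ be the periodic ground state of $-\partial^2+v(1-\cos x)$, with $\int_{-\pi}^\pi u^2=1$. Define
$$J(v)=\Big(\int_{-\pi}^{\pi}u^{-2}dx\Big)^{-1}.$$
This is the tunneling energy: the lowest band rises as $4\pi^2Jk^2$ near $k=0$. In this section $c$ and $C$ denote positive absolute constants, and $\asymp$ means equality up to such factors.

**Theorem 1.** *There are non-increasing functions $w_-(v)\le w_+(v)$, with values in $(0,\infty]$, such that the lattice is extended for $w<w_-$, localized for $w>w_+$, and neither for $w_-<w<w_+$. There are absolute constants $c_*,C_*,v_0>0$ such that*
$$w_-(v)\ge c_*J(v)\quad(v\ge0),\qquad w_+(v)\le C_*J(v)\quad(v\ge v_0).\tag{6}$$

The function $J$ is continuous and positive, and tends to zero as $v\to\infty$. Hence for every $\Gamma>0$, including the eightfold case $\Gamma=1$, shallow lattices are extended and deep lattices are localized. The standard tunneling asymptotics $J\asymp s^{3/4}e^{-2\sqrt s}$ [17], with $s=|V_0|/E_R\to\infty$, turn Eq. (6) into
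$$\Gamma_\pm=w_\pm/v\asymp s^{-1/4}e^{-2\sqrt s}.\tag{7}$$
This is consistent with the self-dual value $w=2J$ of the tight-binding model [5].

The existence and monotonicity of $w_\pm$ follow from Lemma 1. To prove Eq. (6) we first construct an exponential weight and collect estimates for the square lattice.

### A. A weight that avoids resonances

For $l\in\mathbb Z^2$ write $|l|=|l_1|+|l_2|$. Put $d(0)=1$ and $d(q)=\operatorname{dist}(q/\sqrt2,\mathbb Z)$ for integers $q\ge1$. Since $|q^2-2n^2|\ge1$ for integer $n$, we have $d(q)\ge1/(4q)$. Define
$$W(n)=\inf_{q\ge0}d(q)(1+|n-q|)^2,\qquad G(n)=\exp\sum_{i=1}^nW(i).$$
We write $d_l,W_l,G_l$ for the values at $|l|$. The function $G$ is an Agmon-type weight whose growth slows near resonances.

The definition gives $1/[4(1+n)]\le W(n)\le1$ and $W(n\pm1)\le4W(n)$. It also gives $W_l\le(1+|l-l'|)^2d_{l'}$. By Young's inequality, any sequences $z,K$ on $\mathbb Z^2$ therefore satisfy
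$$\|W(z*K)\|_{\ell^2}\le\|dz\|_{\ell^2}\sum_l(1+|l|)^2|K_l|.\tag{8}$$

The weight nevertheless grows exponentially:
$$G(n)\ge e^{n/4096}.\tag{9}$$
To see this, let $\gamma=2^{-11}$ and suppose $W(i)<\gamma$ with $1\le i\le n$. Then some $q\ge1$ satisfies $(1+|i-q|)^2<\gamma/d(q)\le4\gamma q$, which forces $q\le2n$. Each $q$ accounts for at most $2\sqrt{\gamma/d(q)}$ such indices $i$.

The points $q/\sqrt2$ with $0\le q\le2n$ are $1/(8n)$-separated modulo 1. So the $j$th smallest of $d(1),\dots,d(2n)$ is at least $j/(16n)$. The number of such indices is then at most
$$2\sqrt\gamma\sum_{j\le2n}\sqrt{16n/j}\le n/2,$$
which proves Eq. (9).

### B. Estimates for the square lattice

Let $u_0(x)=u(x_1)u(x_2)$, with energy $E_A$ for $-\nabla^2+vV_A$. Put
$$d\mu=u_0^2\,dx,\qquad L=-u_0^{-2}\nabla\cdot u_0^2\nabla,\qquad\lambda=(1+v)^{-1/4}.$$
Each cell $\mathcal C_l=2\pi l+[-\pi,\pi]^2$ has $\mu$-measure one.

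The function $u$ is even. It is non-increasing on $[0,\pi]$, because $u'(0)=u'(\pi)=0$ and $u''/u$ is non-decreasing there. A trial function of width $\lambda$ gives $E_A\le C\lambda^{-2}$, and hence $\int_{-\pi}^\pi x^2u^2\le C\lambda^2$. Harnack's inequality at scale $\lambda$ then gives $u^2\asymp1/\lambda$ within any fixed multiple of $\lambda$ from a well. The Cauchy-Schwarz inequality on $[1,\pi]$ gives $J\le C\lambda^2$.

For $|x-y|\le2\pi$, Cauchy-Schwarz also gives $|f(x)-f(y)|^2\le J^{-1}\int u^2|f'|^2$, with the integral over a period containing both points. Apply this in each coordinate to $e^{ik\cdot x}f$ and to $f$. For periodic $f$ we obtain, in the norm of $L^2(\mathcal C_0,\mu)$,
$$\|(\nabla+ik)f\|^2\ge16J\max_i\operatorname{dist}(k_i,\mathbb Z)^2\,\|f\|^2,\qquad \|\nabla f\|^2\ge J\Big\|f-\int_{\mathcal C_0} f\,d\mu\Big\|^2.\tag{10}$$

The next lemma controls a function under the barriers, uniformly in the depth.

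**Lemma 2.** *Let $\mathcal B=[-5\pi,5\pi]^2$. Suppose $N\ge0$ is Lipschitz and $LN\le b$ weakly in $\mathcal B$, with a constant $b\ge0$. Then*
$$\sup_{\mathcal C_0}N\le C\Big(\int_{\mathcal B}N\,d\mu+b+J\sup_{\mathcal B}N\Big).$$
*If $N$ is periodic, the last term can be omitted.*

*Proof.* Choose $r$ with $\int_{-r}^ru^2=3/4$, so that $r\le\min(C\lambda,3\pi/4)$. Call the squares $2\pi l+[-r,r]^2$ cores.

The local maximum principle [18] states that if $f\ge0$ and $-\nabla^2f\le C\lambda^{-2}f+\beta$ on the disc of radius $\lambda/2$ about $x$, then
$$f(x)\le C'\Big(\lambda^{-2}\int_{\rm disc}f+\beta\lambda^2\Big).\tag{11}$$
Applied to $f=u_0N$, it bounds $N$ on all cores in $\mathcal B$ by $A=C(\int_{\mathcal B}N\,d\mu+b)$.

We extend this bound with two comparison functions. Define an even periodic function $\vartheta$ by $\vartheta(0)=0$ and
$$\vartheta'(x)=u(x)^{-2}\int_x^\pi u^2\big(1-\tfrac43\mathbf 1_{[-r,r]}\big),\qquad0\le x\le\pi .$$
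Then $\vartheta'(0)=0$, and $0\le\vartheta'\le\pi-x$ by monotonicity of $u$. The function $\Theta=\vartheta(x_1)+\vartheta(x_2)$ satisfies $0\le\Theta\le\pi^2$, and $L\Theta\ge2/3$ outside the cores.

Next put
$$S(x)=J\int_{-\infty}^xu(y)^{-2}\int_{-\infty}^yu^2\big(\mathbf 1_{[-\pi,\pi]}-\mathbf 1_{[\pi,3\pi]}\big)\,dy .$$
This function rises from $0$ at $-\pi$ to $1$ at $3\pi$. So $\Xi=\sum_{i,\pm}S(\pm x_i-2\pi)$ is nonnegative, vanishes on $\mathcal C_0$, is at least $1$ on $\partial\mathcal B$, and satisfies $|L\Xi|\le2J$.

With $M=\sup_{\mathcal B}N$, the maximum principle outside the cores gives
$$N\le A+M\Xi+\tfrac32(b+2JM)\Theta .$$
This proves the first claim. For periodic $N$, compare on the torus with $A+\frac32b\Theta$. ∎

### C. Extended phase

Assume $w\le c_*J$. We lift the problem to the four-dimensional torus. Write $F(y,\theta)=\sum_lF_l(y)e^{il\cdot\theta}$ with $y,\theta\in(\mathbb R/2\pi\mathbb Z)^2$, and use the probability measure $d\mu(y)\,d\theta/4\pi^2$. For $\nu>0$ consider the elliptic operator
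$$\mathcal L=-u_0^{-2}D\cdot u_0^2D-\nu\nabla_\theta^2+w(2-\cos\theta_1-\cos\theta_2),\qquad D=\nabla_y+e_2\partial_{\theta_1}+e_4\partial_{\theta_2}.$$
Let $F>0$ be its smooth ground state, normalized to have mean one. Its eigenvalue $\kappa$ lies in $[0,2w]$. Set
$$N(y)=\sum_l(1+|l|)^2|F_l(y)-\delta_{l0}|.$$
We show that $\sup N\le1/2$ implies $\sup N\le1/4$. At fixed $\nu$, $\sup N$ is continuous in $w$ and vanishes at $w=0$. The bound then holds for all $w\le c_*J$.

Suppose $\sup N\le1/2$, so that $1/2\le F\le3/2$. Let $\tilde G=\min(G,n)$ with $n\ge2$, and define
$$h_l=(\tilde G_l-1)F_l,\qquad B^2=\sum_{l\ne0}W_l^2\tilde G_l^2\|F_l\|^2,\qquad\Lambda^2=J^{-1}\langle h,(\mathcal L-\kappa)h\rangle .$$
Only the cosines fail to commute with $\tilde G$. The eigenvalue equation therefore gives a sum over nearest-neighbor pairs:
$$J\Lambda^2=\frac w2\sum_{\langle l,l'\rangle}(\tilde G_l-\tilde G_{l'})^2\operatorname{Re}\langle F_l,F_{l'}\rangle\le Cw(1+B^2).\tag{12}$$

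For a lower bound put $\varphi=h/F$, and let $z$ be its mean. The ground-state representation gives $J\Lambda^2\ge\int F^2|D\varphi|^2\ge\frac14\|D\varphi\|^2$. On the mode $l$, $D$ acts as $\nabla_y+i(l_1e_2+l_2e_4)$. One component of $l_1e_2+l_2e_4$ equals $\pm|l|/\sqrt2$. Thus Eq. (10) gives
$$\sum_ld_l^2\|(\varphi-z)_l\|^2\le C\Lambda^2 .$$
Apply Eq. (8), at each $y$, to $h-zF=(\varphi-z)F$. This yields $\|W(h-zF)\|\le C\Lambda$. Since $h_0=0$ and $\|F_0\|\ge1$, we get $|z|\le C\Lambda$, and hence $B\le C\Lambda$. For small $c_*$, Eq. (12) now gives $B^2\le Cw/J$. Let $n\to\infty$.

We also have $\|\nabla F_0\|^2\le\kappa\|F\|^2\le Cw$, so $\|F_0-1\|^2\le Cw/J$ by Eq. (10). Together with Eq. (9), these bounds give $\int_{\mathcal C_0} N\,d\mu\le C\sqrt{w/J}$.

Kato's inequality, applied to each mode of the eigenvalue equation, gives
$$L|F_l-\delta_{l0}|\le2w\,\delta_{l0}|F_0|+\frac w2\sum_{|l'-l|=1}|F_{l'}|.$$
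Summing, $LN\le Cw$. Lemma 2 and $J\le C$ then give $\sup N\le C\sqrt{w/J}\le1/4$, as required.

It remains to remove $\nu$. The function $f_\nu(x)=u_0(x)F(x,(e_2\cdot x,e_4\cdot x))$ lies between $u_0/2$ and $3u_0/2$. Since $|\nabla_\theta^2F|\le N$, it satisfies $(H-E_A-\kappa)f_\nu=O(\nu)$ uniformly. A subsequence converges as $\nu\to0$ to a solution of $Hf=Ef$ with the same bounds.

Positivity of $f$ gives $H\ge E$. Cutting $f$ off at a large radius gives $E_0\le E$. So $E=E_0$, $f$ is a multiple of $\psi$, and the lattice is extended.

### D. Localized phase

By Lemma 1 it suffices to treat $w=C_*J$. We choose a small constant $m_*$, then a large $C_*$, and finally a large $v_0$. In particular $w\le1$.

Let $0<\varepsilon\le v^{1/4}$, and define
$$f=\frac{\psi_\varepsilon}{\int\psi_\varepsilon},\qquad a_l=\int_{\mathcal C_l}f,\qquad m_2=\int|x|^2f,\qquad B^2=\sum_{l\ne0}W_l^2G_l^2a_l^2 .$$
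Comparison with $v=w=0$ in Lemma 1 gives $f\le f(0)e^{-\sqrt\varepsilon|x|^2/2}$. All weighted sums below are therefore finite, and $m_2$ is continuous in $\varepsilon$.

Use $u_0$ times a fixed cutoff in $\mathcal C_0$ as a trial function. This gives
$$0\le\kappa:=E_\varepsilon-E_A\le4w+C(1+\varepsilon)\lambda^2,$$
which tends to zero uniformly in $\varepsilon$ as $v\to\infty$. Integrating the eigenvalue equation gives $v\int V_Af\le E_\varepsilon\le C\lambda^{-2}$. With Eq. (9), it follows that
$$\int\operatorname{dist}(x,2\pi\mathbb Z^2)^2f\le C\lambda^2,\qquad m_2\le C\lambda^2+CB.\tag{13}$$

Equation (11) gives $f(0)\le C\lambda^{-2}$. At $\varepsilon=v^{1/4}$, the Gaussian bound and the first part of Eq. (13) then give $m_2\le m_*/2$ for large $v$. We show in three steps that $m_2\le m_*$ implies $B\le1$ and $m_2\le m_*/2$. By continuity these bounds then hold for all $\varepsilon\in(0,v^{1/4}]$.

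*Step 1: weighting the ground state costs only tunneling energy.* Let $X(x)=J\int_0^xu^{-2}$. It maps $[2\pi n-\pi,2\pi n+\pi]$ onto $[n-\frac12,n+\frac12]$ and is convex on $[0,\pi]$. Interpolate $G$ linearly and put
$$Y(x)=G\big(|X(x_1)|+|X(x_2)|\big)-1 .$$
Then $0\le Y\le C|x|$ on $\mathcal C_0$, and $Y\asymp G_l$ on $\mathcal C_l$ for $l\ne0$. Since $\int_{-\pi}^\pi u^2X'^2=J$, we also have $\int_{\mathcal C_l}|\nabla Y|^2d\mu\le CJW_l^2G_l^2$.

The function $N=f/u_0$ satisfies $LN\le\kappa N$. For $M_l=\sup_{\mathcal C_l}N$, Lemma 2 and $u_0\le C/\lambda$ give
$$M_l\le C\sum_{|l'-l|_\infty\le2}\big[a_{l'}/\lambda+(\kappa+J)M_{l'}\big].$$
The weight $W_lG_l$ changes by a bounded factor between neighbors. For large $v$ we can therefore absorb the last term in the weighted $\ell^2$ norm. The equality in Eq. (5) gives
$$Q:=Q(Yf)\le CJ\sum_lW_l^2G_l^2M_l^2\le CJ\lambda^{-2}(1+B^2).$$
With $\Lambda^2=\lambda^2Q/w$, this reads
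$$\Lambda^2\le(C/C_*)(1+B^2).\tag{14}$$

*Step 2: a lower bound in momentum space.* Let $p=\hat f$ and $\varphi=\widehat{Yf}/p$. Write $k=n+k'$ with $n\in\mathbb Z^2$ and $|k'|\le1$. Equation (13) gives
$$1-p(k)=\int(1-\cos k\cdot x)f\le C|n|^2\lambda^2+m_2 .$$
Hence $p\ge1/2$ on the square $|k|_\infty\le R+3$, where $R=\lfloor c/\lambda\rfloor$.

Let $\mathcal Z=[-\frac12,\frac12)^2$, and let $\varphi^{\rm per}=\sum_lz_le^{-2\pi ik\cdot l}$ be the periodic extension of $\varphi|_{\mathcal Z}$. Join $0$ to $n$ by unit steps and use the terms $j=1,3$ of Eq. (5). For $|n|_\infty\le R+2$ this gives
$$\|\varphi-\varphi^{\rm per}\|^2_{L^2(\mathcal Z+n)}\le CRQ/v\le C\Lambda^2.\tag{15}$$

The terms $j=2,4$ show that at least one of the $(2R+1)^2$ cells with $|n|_\infty\le R$ satisfies
$$\sum_{j=2,4}\|\varphi(\cdot+e_j)-\varphi\|^2_{L^2(\mathcal Z+n)}\le\frac{CQ}{wR^2}\le C\Lambda^2 .$$
By Eq. (15) the same bound holds for $\varphi^{\rm per}$. One of $e_2\cdot l$ and $e_4\cdot l$ equals $\pm|l|/\sqrt2$. Parseval's identity therefore yields
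$$\sum_{l\ne0}d_l^2|z_l|^2\le C\Lambda^2.\tag{16}$$

*Step 3: return to position space.* Let $\chi(x)=\prod_i[\sin(x_i/2)/(x_i/2)]^4$. It is nonnegative, it is bounded below on $\mathcal C_0$, and $\hat\chi$ is supported in $[-2,2]^2$. It also satisfies
$$\sum_l(1+|l|)^2\chi(x-2\pi l)\le C(1+|x|^2),\qquad1-\chi(x)+\sum_{l\ne0}\chi(x-2\pi l)\le C|x|^2 .$$
Define $K_l=\int\chi(x-2\pi l)f$ and $A_l=\int\chi(x-2\pi l)Yf$. For small $m_*$,
$$\sum_l(1+|l|)^2K_l\le C,\qquad K_0\ge\tfrac12,\qquad\sum_{l\ne0}K_l\le Cm_2 .$$

In momentum space, $A_l=(2\pi)^{-2}\int\hat\chi\,p\,\varphi\,e^{2\pi ik\cdot l}dk$. Replacing $\varphi$ by $\varphi^{\rm per}$ turns this into $(z*K)_l$. By Eq. (15) and Parseval's identity, the error has $\ell^2$ norm at most $C\Lambda$. Equations (8) and (16) then give
$$\|W(A-z_0K)\|_{\ell^2}\le C\Lambda.\tag{17}$$

The component $l=0$ of Eq. (17) gives $|z_0|\le2A_0+C\Lambda$. Equation (13) and $W_l^{-1}\le4(1+|l|)$ give $A_0\le C\lambda+CB$. For $l\ne0$, positivity of $f$ gives $A_l\ge cG_la_l$. The remaining components of Eq. (17) thus imply
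$$B\le C\Lambda+Cm_2(\Lambda+\lambda+B).$$
For small $m_*$ we obtain $B\le C(\Lambda+\lambda)$. For large $C_*$, Eq. (14) then gives $B^2\le C/C_*+C\lambda^2$. Taking $C_*$ and $v_0$ large and using Eq. (13), we get $B\le1$ and $m_2\le m_*/2$, as required.

Step 1 now bounds $f$ on $\mathcal C_l$ by $C\lambda^{-2}/(W_lG_l)$, uniformly in $\varepsilon$. Also $f(0)=\max f\ge a_0/4\pi^2\ge c$. Letting $\varepsilon\to0$ in $\psi_\varepsilon=f/f(0)$ and using Eq. (9), we find
$$\psi(x)\le C\lambda^{-2}e^{-c|x|}.$$
This completes the proof of Theorem 1. ∎

## IV. Transport Properties

We now follow the release protocol of Ref. [4]. The BEC starts in the positive minimizer of the GP energy with the trap, and evolves by Eq. (2) without it. Its conserved energy above the bottom of the spectrum is
$$\delta=\langle\Psi,(H-E_0)\Psi\rangle+\frac g2\int|\Psi|^4 .$$
At fixed $g$, $\delta\to0$ as $\omega\to0$. To see this, take a compactly supported near-minimizer of $H$, and superpose many distant copies along translations that nearly preserve the potential. Both terms are then arbitrarily small for this trial state.

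We also allow arbitrary laser phases, $e_j\cdot x\to e_j\cdot x+\alpha_j$. By Kronecker's theorem every such potential is a uniform limit of translates of Eq. (1), and conversely. So $E_0$ is unchanged. The labels "extended" and "localized" still refer to the parameters $(v,w)$.

**Theorem 2.** *Fix $g\ge0$ and any laser phases.*

*(a) In the extended phase there is a number $\sigma\in(0,1]$, independent of $g$ and of the phases, and non-increasing in $v$ and $w$, with the following property. As $\omega\to0$ at fixed $\omega t$,*
$$\frac{\langle|x|^n\rangle_t}{\langle|x|^n\rangle_0}\to(1+\sigma\omega^2t^2)^{n/2}\quad(n=1,2),\qquad\frac{\delta}{\varepsilon\langle|x|^2\rangle_0}\to1.\tag{18}$$

*(b) In the localized phase, for every $\eta>0$ there are $\delta_\eta,C_\eta>0$ such that $\delta\le\delta_\eta$ implies*
$$|\langle f\rangle_t-\langle f\rangle_0|\le C_\eta+\eta\sqrt\delta\,|t|\tag{19}$$
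*for all $t$ and all $f(x)$ with $|\nabla f|\le1$. If $g=0$ and the phases vanish, then in addition*
$$\sup_t\big\|\Psi(t)-e^{-iE_0t}\psi/\|\psi\|_2\big\|_2\to0\qquad(\omega\to0).$$

Equation (18) says that $\langle|x|^2\rangle_t\simeq\langle|x|^2\rangle_0+4\sigma\delta t^2$. The ballistic coefficient, meaning the ratio of the expansion speed to its free value $2\sqrt\delta$, is thus $\sqrt\sigma$. By Eq. (19), the corresponding ratio for the mean radius tends to zero in the localized phase.

### A. Ballistic expansion

We use the ground-state factorization familiar from effective-mass theorems for periodic lattices [19], together with two standard results.

The first is homogenization [20]. Let $a$ be uniformly almost periodic with $\inf a>0$, and put $a_h(X)=a(X/h)$. There is a constant symmetric matrix $\sigma$, lying between $\inf a$ and the mean of $a$, which is the same for all uniform limits of translates of $a$. As $h\to0$, the energies $\int a_h|\nabla\phi|^2$ Gamma-converge to $\int\nabla\bar\phi\cdot\sigma\nabla\phi$ on bounded domains. If $\phi_h\rightharpoonup\phi$ in $H^1$ and $\nabla\cdot(a_h\nabla\phi_h)$ is bounded in $L^2$, then $a_h\nabla\phi_h\rightharpoonup\sigma\nabla\phi$.

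The second is well-posedness [21]. The defocusing cubic Schrödinger equation on $\mathbb R^2$, with a bounded real potential and $H^1$ data, has a global solution conserving mass and energy. It is unique among weak solutions bounded in $H^1$.

Let $U$ be the function in Eq. (4), with the laser phases inserted and scaled so that $U^2$ has mean one. Take $a=U^2$. At zero phases $a$ is invariant under rotation by $\pi/2$, so $\sigma$ is a scalar. Put
$$h=\varepsilon^{1/4},\qquad X=hx,\qquad\tau=h^2t=\omega t/2,\qquad\Psi=h\,e^{-iE_0t}U(x)\phi_h(X,\tau).$$
The trapped energy above $E_0$ is exactly
$$h^2\int\Big(a_h|\nabla\phi_h|^2+a_h|X|^2|\phi_h|^2+\frac g2a_h^2|\phi_h|^4\Big)dX .$$

The minimizers are bounded in $H^1$ and have bounded second moments. They are therefore precompact in $L^2\cap L^4$. By Gamma-convergence they tend to the unique nonnegative normalized minimizer $\phi_*$ of
$$\int\Big(\sigma|\nabla\phi|^2+|X|^2|\phi|^2+\frac{g_*}2|\phi|^4\Big)dX,\qquad g_*=g\cdot\operatorname{mean}(U^4).$$
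Each of the three terms is lower semicontinuous and their sum converges, so each converges separately.

Stationarity of $\phi_*$ under dilation says that the trap term equals the sum of the other two. This gives the last limit in Eq. (18). For $g=0$ we also get $(E_\varepsilon-E_0)/\sqrt\varepsilon\to2\sqrt\sigma$. Lemma 1 then shows that $\sigma$ is non-increasing in $v$ and $w$.

After release,
$$ia_h\partial_\tau\phi_h=-\nabla\cdot(a_h\nabla\phi_h)+ga_h^2|\phi_h|^2\phi_h .$$
Energy conservation bounds $\phi_h$ in $H^1$ and $a_h\partial_\tau\phi_h$ in $H^{-1}$. Pairing these bounds gives $\|\phi_h(\tau)-\phi_h(\tau')\|_2^2\le C|\tau-\tau'|$, with $C$ independent of $h$. For any $R\ge0$, the continuity equation gives
$$\frac d{d\tau}\big\|(|X|-R)_+\sqrt{a_h}\,\phi_h\big\|_2\le2\big\|\sqrt{a_h}\,\nabla\phi_h\big\|_{L^2(|X|>R)}.\tag{20}$$
Taking $R=0$ bounds the second moment. Hence $\phi_h$ is precompact in $C([0,T];L^2\cap L^4)$.

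After integration against a smooth test function of $\tau$, the term $\nabla\cdot(a_h\nabla\phi_h)$ is bounded in $L^2$, so the fluxes converge. Every limit thus solves $i\partial_\tau\phi=-\sigma\nabla^2\phi+g_*|\phi|^2\phi$ with initial value $\phi_*$. By uniqueness it is the scaling solution [22]
$$\phi=\frac1b\,\phi_*\Big(\frac Xb\Big)\exp\Big(\frac{i\dot b|X|^2}{4\sigma b}-i\mu_*\int_0^\tau b^{-2}\Big),\qquad b=\sqrt{1+4\sigma\tau^2},$$
where $\mu_*$ is the chemical potential of $\phi_*$. Since the second moments are bounded, Eq. (18) follows for $n=1$.

For $n=2$ we must control the tails. The conserved energies converge and so do the quartic terms, so the kinetic energies converge at each $\tau$. Lower semicontinuity on $|X|<R$ gives
$$\limsup_{h\to0}\int_{|X|>R}a_h|\nabla\phi_h|^2\le\sigma\int_{|X|>R}|\nabla\phi|^2 .$$
The initial second moments converge. Integrating Eq. (20) and letting $h\to0$, then $R\to\infty$, shows that the tails of the second moment vanish. This proves (a).

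### B. Absence of ballistic expansion

We first show that every low-energy state concentrates on well-separated islands. Take zero phases and $\varepsilon=0$. Let $\Phi_n$ be normalized with $Q(\Phi_n)\to0$, and put $p=\hat\psi$ and $\varphi_n=\hat\Phi_n/p$.

Since $p$ is continuous and positive, $\varphi_n$ is bounded in $L^2_{\rm loc}$. By Eq. (5), $\varphi_n(\cdot+q)-\varphi_n\to0$ in $L^2_{\rm loc}$ for every $q\in\mathcal M$. Any vague limit of $|\varphi_n|^2dk$ is thus invariant under a dense group of translations, so it is a multiple of Lebesgue measure. The kinetic energies are bounded, so no mass escapes to large $k$, and the multiple is $\|\psi\|_2^{-2}$. Writing $\int e^{iq\cdot x}|\Phi_n|^2$ in momentum space now gives
$$\int\Pi\,|\Phi_n|^2\to\|\psi\|_2^{-2}\int\Pi\,\psi^2\tag{21}$$
for $\Pi=e^{iq\cdot x}$ with $q\in\mathcal M$. It extends to uniform limits of linear combinations of these functions.

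Given $\eta$, choose $R$ so that the disc of radius $R$ carries at least a fraction $1-\eta$ of $\psi^2$. Let
$$\mathcal A=\{y\in2\pi\mathbb Z^2:V_B(y)<\rho\}.$$
For $y,y'\in\mathcal A$ we have $V_B(y-y')<4\rho$, while $V_B>0$ at nonzero lattice points. For small $\rho$, distinct points of $\mathcal A$ are therefore more than $8R$ apart.

Take a smooth cutoff $0\le\zeta\le1$ that equals $1$ for $|x|\le R$ and $0$ for $|x|\ge2R$. Put
$$\Pi(x)=\sum_{y\in2\pi\mathbb Z^2}\zeta(x-y)\,(1-V_B(y)/\rho)_+ .$$
This function is admissible in Eq. (21). Indeed, the last factor is a uniform limit of trigonometric polynomials in $(e_2\cdot y,e_4\cdot y)$, and $\sum_y\zeta(x-y)e^{iq\cdot y}$ is $e^{iq\cdot x}$ times a periodic function.

Since $\zeta\le\Pi\le1$, there is $\delta_\eta>0$ with the following property. Every normalized $\Phi$ with $Q(\Phi)\le2\delta_\eta$ has mass at most $2\eta$ outside the discs of radius $2R$ about $\mathcal A$.

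For general phases, translate coordinates so that the potential is within $\delta_\eta$ of that in Eq. (1). Since $g\ge0$, energy conservation then gives this concentration for $\Psi(t)$ at all times, on one fixed family of discs.

Define a map $T$ that collapses each disc to its center. Within distance $4R$ of $y\in\mathcal A$ set
$$T(x)=y+2(|x-y|-2R)_+\frac{x-y}{|x-y|},$$
and elsewhere set $T(x)=x$. Then $\tilde f=f\circ T$ satisfies $|\tilde f-f|\le2R$ and $|\nabla\tilde f|\le2$, and it is constant on each disc.

Let $j=\operatorname{Im}\bar\Psi\nabla\Psi$. The identity $|\nabla\Psi|^2=|\nabla|\Psi||^2+|j|^2/|\Psi|^2$, together with $H\ge E_0$ applied to $|\Psi|$, gives $\int|j|^2/|\Psi|^2\le\delta$. By the continuity equation and Cauchy-Schwarz,
$$\Big|\frac d{dt}\langle\tilde f\rangle_t\Big|=2\Big|\int\nabla\tilde f\cdot j\Big|\le4\sqrt{2\eta}\,\sqrt\delta .$$
Integrating in time and renaming $\eta$ proves Eq. (19).

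Finally, for $g=0$ and zero phases, $\psi_\varepsilon\to\psi$ in $L^2$ by monotone convergence. Since $\psi$ is an eigenfunction, unitarity gives the last assertion of Theorem 2. ∎

## V. Conclusion

We have proved that the crossover found in Ref. [4] connects two distinct phases of the continuum lattice. The extended phase has a pure Bragg spectrum and a self-similar ballistic expansion. The localized phase has an exponentially bound ground state and a vanishing ballistic coefficient. In the weak-trap limit the threshold is not a fixed value of $\Gamma$: it falls with the depth according to Eq. (7), for every fixed repulsive interaction. In the same limit, deepening the lattice never increases the relative expansion rate $\omega\sqrt\sigma$.

Three limitations remain. We have not proved that $w_-=w_+$, as numerical work suggests [5], but only that their ratio is bounded in deep lattices. The constants are not evaluated, so we do not obtain the numerical value of the critical depth at $\Gamma=1$. Finally, Theorem 2 concerns fixed $g$ and a weak trap, and does not describe the Bose glass at finite density or the rotating lattice.

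## References

[1] S. Aubry and G. André, Ann. Israel Phys. Soc. **3**, 133 (1980).

[2] L. Sanchez-Palencia and L. Santos, Phys. Rev. A **72**, 053607 (2005).

[3] K. Viebahn *et al.*, Phys. Rev. Lett. **122**, 110404 (2019).

[4] Z.-X. Niu, Y. Tai, J. Shi, and W. Zhang, arXiv:2002.09159.

[5] A. Szabó and U. Schneider, Phys. Rev. B **101**, 014205 (2020).

[6] M. Sbroscia *et al.*, Phys. Rev. Lett. **125**, 200604 (2020).

[7] R. Gautier, H. Yao, and L. Sanchez-Palencia, Phys. Rev. Lett. **126**, 110401 (2021); Z. Zhu *et al.*, arXiv:2307.09527.

[8] J.-C. Yu *et al.*, Nature **633**, 338 (2024); B. Song *et al.*, arXiv:2609.05589.

[9] S. M. Kozlov, Dokl. Akad. Nauk SSSR **271**, 532 (1983).

[10] Y. Karpeshina, Y.-R. Lee, R. Shterenberg, and G. Stolz, Commun. Math. Phys. **354**, 85 (2017).

[11] J. Fröhlich, T. Spencer, and P. Wittwer, Commun. Math. Phys. **132**, 5 (1990); K. Bjerklöv, Ann. Henri Poincaré **8**, 687 (2007).

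[12] J. Bourgain, M. Goldstein, and W. Schlag, Acta Math. **188**, 41 (2002); J. Bourgain, Geom. Funct. Anal. **17**, 682 (2007).

[13] H. Cao, Y. Shi, and Z. Zhang, arXiv:2603.07180; Z. Wang, J. You, and Q. Zhou, arXiv:2603.10649.

[14] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970). For related inequalities see A. Messager, S. Miracle-Solé, and C. Pfister, *ibid.* **58**, 19 (1978), and J. Fröhlich and Y. M. Park, *ibid.* **59**, 235 (1978).

[15] T. Miyao, arXiv:1608.00648.

[16] H. Berestycki, L. Caffarelli, and L. Nirenberg, Ann. Scuola Norm. Sup. Pisa **25**, 69 (1997).

[17] E. M. Harrell, Ann. Phys. (N.Y.) **119**, 351 (1979); W. Zwerger, J. Opt. B **5**, S9 (2003).

[18] Q. Han and F. Lin, *Elliptic Partial Differential Equations* (AMS, 2011), Theorem 4.1.

[19] G. Allaire and A. Piatnitski, Commun. Math. Phys. **258**, 1 (2005); C. Sparber, arXiv:math-ph/0410017.

[20] V. V. Jikov, S. M. Kozlov, and O. A. Oleinik, *Homogenization of Differential Operators and Integral Functionals* (Springer, 1994), Chaps. 5 and 7.

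[21] T. Cazenave, *Semilinear Schrödinger Equations* (AMS, 2003), Chaps. 3, 4 and 6.

[22] Yu. Kagan, E. L. Surkov, and G. V. Shlyapnikov, Phys. Rev. A **54**, R1753 (1996); L. P. Pitaevskii and A. Rosch, Phys. Rev. A **55**, R853 (1997).
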